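\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{\bf Localization at Scale $W^2$ for Gaussian Band Matrices\\ with General Variance Profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvectors of $N\times N$ Hermitian random matrices whose entries vanish at distance more than $W$ from the diagonal. We prove that they decay exponentially on the conjectured scale $W^2$ for Gaussian band matrices, real or complex, with any compactly supported variance profile that is comparable to a monotone one. This includes the classical model with a sharp cutoff, which Drogin left open. For that model the bound survives the addition of an arbitrary bounded band matrix. Earlier bounds at this scale require the off-diagonal blocks to be either fully random or multiples of the identity. Our proof does not vary the off-diagonal blocks. It stretches one column of an inverse Schur complement, and one step in controlling the cost of doing so uses the eigenvalue-gap comparison for Dyson Brownian motion of Mangoubi and Vishnoi.
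\end{abstract}

\tableofcontents

\section{Introduction}

Given integers $W\le N$, let $H$ be an $N\times N$ Hermitian matrix with independent entries, where $H_{xy}$ has variance of order $1/W$ if $|x-y|\le W$ and is zero otherwise. Over how many coordinates does an eigenvector of $H$ spread? Simulations \cite{CMI} and a supersymmetric calculation \cite{FM} predict about $W^2$. Eigenvectors should therefore be localized when $W\ll\sqrt N$ and delocalized when $W\gg\sqrt N$, whatever the shape of the variance profile. This conjecture is a standard model for the Anderson transition.

The delocalized half is known in wide generality. \cite{YY} prove it for a Gaussian block model, and \cite{ER,FYY} treat general variance profiles.

Work on the localized half cuts $H$ into $W\times W$ blocks, which makes it block tridiagonal. For various Gaussian models, the localization length was bounded by $W^8$ in \cite{Sch}, by $W^7$ in \cite{PSSS}, and by $W^4$ in \cite{CS,CPSS}. A nearly sharp bound for the Wegner orbital model was announced in \cite{Gol}. Drogin \cite{D25} proved the sharp bound $W^2$, also for non-Gaussian entries, under the assumption that {\em every} entry of the off-diagonal blocks is random with variance of order $1/W$. Poisson eigenvalue statistics in the localized regime are studied in \cite{FZ}.

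The matrix in the first paragraph does not satisfy this assumption, because its off-diagonal blocks are triangular. The second open question in \cite{D25} asks for the bound $W^2$ for more general matrices and names two cases: identity blocks, and the ``proper'' band matrix with triangular blocks. Multiples of the identity have since been treated in \cite{D26,Yin}. For the proper band matrix we know of no bound better than $W^4$. We also know of no sharp bound for a profile that tends to zero at the edge of the band.

\medskip\noindent
{\bf Our contributions.} We prove the bound $W^2$ for the proper Gaussian band matrix, and for every compactly supported profile comparable to a monotone one; see Theorem \ref{thm_band}. We also prove it when the noise is confined to the diagonal blocks and the rest of the matrix is arbitrary, subject to a mild rank condition; see Theorem \ref{thm_block}.

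One step uses a lemma that Mangoubi and Vishnoi \cite{MV} developed for private matrix approximation.
Under a coupling of Dyson Brownian motions, each eigenvalue gap of $D+G$, with $G$ a GOE or GUE matrix, is at least the corresponding gap of $G$. This holds for every Hermitian $D$. We take $D$ to be the self-energy of the rest of the system, which has very large norm and no usable structure.
To show that a quantity is not concentrated, we stretch it with an injective map and compare densities. A similar argument appears in \cite{MV}, where the quantity is an eigenvalue gap. Here it is the growth of the resolvent across one block.

The passage from such fluctuations to exponential decay is due to Schenker \cite{Sch}, following a suggestion of Aizenman. Density comparisons of Mermin--Wagner type were brought into that scheme by \cite{CPSS,D25}. What is new here is the map, which changes only two diagonal blocks and costs the optimal amount, together with the estimates that make it applicable.

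\section{Main results}

We work over $\F=\mathbb R$ ($\beta=1$) or $\F=\mathbb C$ ($\beta=2$). A {\em Gaussian matrix with variances $S_{xy}$} is a Hermitian matrix $G$ whose entries on and above the diagonal are independent centered Gaussians with $\E|G_{xy}|^2=S_{xy}$. If $\beta=2$, the off-diagonal entries have i.i.d.\ real and imaginary parts. A {\em standard} GOE or GUE matrix of size $m$ has density proportional to $\exp(-\frac{\beta m}{4}\tr Y^2)$. Its variances are $1/m$ off the diagonal and $2/(\beta m)$ on it.

Throughout, $K\ge2$ is a fixed parameter. The positive constants $c,C,W_0$ depend only on $K$ and, where one is present, on the profile $f$. We always assume $W\ge W_0$. For a matrix $H$ with orthonormal eigenvectors $\psi_k$ and eigenvalues $\lambda_k$, write
\[
\mathcal Q(x,y):=\E\sum_{k:\,|\lambda_k|\le K}|\psi_k(x)\psi_k(y)|.
\]

\subsection{Localization of band matrices}

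A {\em profile} is a non-increasing function $f:[0,\infty)\to[0,1]$ with $f(0)=1$ that is positive on $[0,1)$ and zero on $(1,\infty)$. Let $d(x,y)$ be the distance on $\{1,\dots,N\}$, viewed either as an interval or as a cycle.

\begin{theorem}[General variance profiles]\label{thm_band}
Let $f$ be a profile and let $G$ be an $N\times N$ Gaussian matrix whose variances satisfy
\[
K^{-1}f\big(d(x,y)/W\big)\le WS_{xy}\le Kf\big(d(x,y)/W\big).
\]
Let $M$ be a deterministic Hermitian matrix with $\|M\|\le K$, such that $M_{xy}=0$ whenever $f(d(x,y)/W)<1/K$. Then $H=M+G$ satisfies, for all $N,x,y$,
\begin{equation}\label{eq_main}
\mathcal Q(x,y)\le W^{C}\exp\left(-c\,\frac{d(x,y)}{W^2}\right).
\end{equation}
\end{theorem}

\noindent
We prove Theorem \ref{thm_band} in Section \ref{sec_band}. The choice $f=\mathbf 1_{[0,1]}$ gives the proper band matrix, and $M$ may then be any band matrix of bounded norm. The tent $f(t)=(1-t)_+$ and smooth bump functions are also allowed. The variances need not be translation invariant.

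By Markov's inequality and a union bound, \eqref{eq_main} has the following consequence. With probability at least $1-1/N$, every eigenvector with $|\lambda_k|\le K$ has a center $x_k$ such that
\[
|\psi_k(y)|\le N^4W^Ce^{-c\,d(x_k,y)/W^2}\qquad\text{for all } y.
\]
In particular, these eigenvectors are localized when $W^2\log N\ll N$. If $W\ge C\log N$, we can enlarge $K$ so that, with high probability, this covers the whole spectrum. The exponent $2$ is optimal: for $M=0$ and the normalized profiles admitted in \cite{ER}, the bulk eigenvectors are delocalized once $W\ge N^{1/2+\eps}$.

\begin{theorem}[Noise on the diagonal blocks only]\label{thm_block}
Let $M$ be a deterministic Hermitian block tridiagonal matrix with $W\times W$ blocks and $\|M\|\le K$. Suppose each block $M_{i,i+1}$ has at most $W/100$ singular values below $1/K$. Let $H$ be obtained by adding independent standard GOE or GUE matrices to the diagonal blocks. Then \eqref{eq_main} holds with $d(x,y)=|x-y|$.
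\end{theorem}

\noindent
The proof is also in Section \ref{sec_band}. Unlike the blocks in the block Anderson model of \cite{D26,Yin}, those of $M$ may be singular and may vary with $i$. We do not recover the dependence on a small coupling constant studied in \cite{Yin}.

\subsection{Decay of the inverse of a block tridiagonal matrix}

Both theorems follow from one estimate. Split $\{1,\dots,W\}$ into the {\em halves} $\{1,\dots,\lfloor W/2\rfloor\}$ and its complement. Call a $W\times W$ Gaussian matrix {\em admissible} if $S_{xy}\le K/W$ for all $x,y$, and $S_{xy}\ge 1/(KW)$ whenever $x$ and $y$ lie in the same half.

\begin{definition}[Regular chain]\label{def_chain}
Let $H$ be block tridiagonal with $n$ diagonal blocks $V_i=A_i+G_i$ of size $W$, and with $H_{i,i+1}=T_i=H_{i+1,i}^*$. Assume that the $A_i$ are Hermitian and that all the $A_i,T_i,G_i$ are independent. We call $H$ a {\em $K$-regular chain} if there are deterministic diagonal matrices $\Lambda^+,\Lambda^-$ with diagonal entries $\Lambda^\pm_x\ge1$ such that:
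\begin{enumerate}
\item[(i)] At most $W/100$ of the entries $\Lambda^-_x$ exceed $K$.
\item[(ii)] Each $G_i$ is admissible, and its variances satisfy $KWS_{xy}\ge(\Lambda^\pm_x\Lambda^\pm_y)^{-2}$ for both signs.
\item[(iii)] For each $i$ we have $\E\|T_i\|\le K$. Moreover, with probability at least $1-e^{-W/K}$, the norms $\|A_i\|$, $\|\Lambda^+T_i\|$, $\|\Lambda^-T_i^*\|$ are at most $K$, and $T_i$ has at most $W/100$ singular values below $1/K$.
\end{enumerate}
\end{definition}

\noindent
The weights $\Lambda^\pm$ let the noise be weak in the corners of a diagonal block, provided the corresponding rows and columns of $T_i$ are small.

\begin{theorem}[Fractional moment bound]\label{thm_chain}
For every $K$-regular chain, the $(n,1)$ block of $H^{-1}$ satisfies
\[
\E\|H^{-1}(n,1)\|^{1/4}\le W^Ce^{-cn/W}.
\]
\end{theorem}

\noindent
Section \ref{sec_overview} outlines the proof and Section \ref{sec_chain} gives it in full.

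\subsection{Eigenvalue gaps and spreading of solutions}

Theorem \ref{thm_chain} rests on two facts about a single block. Neither requires a bound on $\|D\|$.

\begin{lemma}[Few small eigenvalues]\label{lemma_small}
There is $\eps=\eps(K)>0$ such that, for every admissible $G$ and every Hermitian $D$, with probability at least $1-e^{-cW}$ the matrix $D+G$ has at most $W/100$ eigenvalues in $(-\eps,\eps)$.
\end{lemma}

\begin{lemma}[Solutions are spread out]\label{lemma_spread}
Let $G$ be admissible, $D$ Hermitian, and $\phi\in\F^W$. Suppose $\|Dv\|\le L'\|v\|$ for all $v$ in a subspace of codimension at most $W/50$. Let $Q$ be a $W\times W$ matrix with at most $W/16$ singular values below $1/K$. Then, with probability at least $1-e^{-cW}$, every solution of $(D+G)v=\phi$ satisfies $\|Qv\|\ge c'\|v\|$, where $c'=c'(K,L')>0$.
\end{lemma}

\noindent
These are proved in Sections \ref{sec_small} and \ref{sec_spread}. We obtain Lemma \ref{lemma_small} from the gap comparison; the Minami-type estimate \cite[Theorem 2]{APSSS} could replace it at that step. Lemma \ref{lemma_spread} is a simple form of no-gaps delocalization in the sense of \cite{RV}.

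\section{Preliminaries}

\subsection{Gaussian matrices}

If $S_{xy}\ge S'_{xy}$ for all $x,y$, then a Gaussian matrix with variances $S$ is, in law, a sum of independent ones with variances $S'$ and $S-S'$. We call this {\em splitting}. The next two facts are standard; see \cite[Section 4.4]{Ver} and \cite[Section 2.6]{AGZ}.

\begin{lemma}\label{lemma_standard}
(a) Let $Z$ be a $W\times W$ matrix with independent centered Gaussian entries, possibly subject to Hermitian symmetry, of variance at most $K/W$. Then $\E\|Z\|\le C$ and $\P(\|Z\|>C)\le e^{-W}$.

(b) Fix $\delta>0$. For large $m$, with probability at least $1-e^{-c(\delta)m}$, the empirical spectral distribution of a standard GOE or GUE matrix of size $m$ is within $\delta$ of the semicircle law in Kolmogorov distance.
\end{lemma}

\subsection{Gap comparison for Dyson Brownian motion}

\begin{lemma}[{\cite[Lemma 2.3]{MV}}]\label{lemma_comparison}
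Let $D$ be Hermitian and let $Y$ be a positive multiple of a GOE or GUE matrix. The eigenvalues $\gamma_1\ge\gamma_2\ge\cdots$ of $D+Y$ and $\xi_1\ge\xi_2\ge\cdots$ of $Y$ can be coupled so that $\gamma_i-\gamma_{i+1}\ge\xi_i-\xi_{i+1}$ for all $i$.
\end{lemma}

\noindent
The coupling drives two Dyson Brownian motions, started from the spectrum of $D$ and from zero, with the same noise. Monotonicity of the gaps was used earlier by Tsai \cite{Tsai} to construct the infinite-particle dynamics.

\subsection{An a priori bound}

\begin{lemma}[{\cite{AM}; see \cite[Chapter 8]{AW}}]\label{lemma_apriori}
Let $Z$ be a Hermitian matrix and $0<s<1$. Add to its diagonal entries at $x$ and $y$ independent Gaussians of variance at least $\sigma^2$ (a single one if $x=y$), and call the result $Z'$. Then $\E|(Z')^{-1}_{xy}|^s\le C_s\sigma^{-s}$.
\end{lemma}

\noindent
In our models every diagonal entry has an independent Gaussian part of variance at least $1/(KW)$. Hence, for $s\le1/2$, each submatrix of size at most $W\times W$ of the inverse of a principal submatrix of $H-E$ has $\E\|\cdot\|^s\le W^C$. This remains true if we condition on everything except the diagonal noise in the rows and columns of that submatrix. All inverses below exist almost surely.

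\subsection{Schur complements}\label{sec_schur}

For a chain $H$ and a unit vector $e\in\F^W$, let $(u_1,\dots,u_n):=H^{-1}(e,0,\dots,0)$. Eliminating blocks from the right, put $\Sigma_n:=0$ and
\begin{equation}\label{eq_right}
\Gamma_i:=V_i-\Sigma_i,\qquad X_i:=\Gamma_i^{-1},\qquad \Sigma_{i-1}:=T_{i-1}X_iT_{i-1}^*.
\end{equation}
Then $u_1=X_1e$ and $u_i=-X_iT_{i-1}^*u_{i-1}$. Eliminating from the left, put $\Sigma'_1:=0$, $\phi_1:=e$, and
\[
\Sigma'_{i+1}:=T_i^*(V_i-\Sigma_i')^{-1}T_i,\qquad \phi_{i+1}:=-T_i^*(V_i-\Sigma_i')^{-1}\phi_i.
\]
Then, with the term $T_nu_{n+1}$ read as zero,
\begin{equation}\label{eq_left}
(V_i-\Sigma_i')u_i+T_iu_{i+1}=\phi_i,\qquad (V_i-\Sigma_i-\Sigma_i')u_i=\phi_i.
\end{equation}
The self-energies $\Sigma_i,\Sigma_i'$ and the vector $\phi_i$ do not depend on $V_i$.

\section{Overview of the proof of Theorem \ref{thm_chain}}\label{sec_overview}

This section is informal. At first we take the $G_i$ to be GOE matrices and $\Lambda^\pm=I$.

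\subsection{Obtaining decay from fluctuations}

\subsubsection{The approach of \cite{D25}}

The quantity $\log\|u_n\|$ is a sum of increments $r_j=\log(\|u_j\|/\|u_{j-1}\|)$. Suppose that, after some conditioning, these are independent and fluctuate on the scale $W^{-1/2}$. Then $(\E\|u_n\|^s)^2\le e^{-cn/W}\E\|u_n\|^{2s}$, and Lemma \ref{lemma_apriori} gives the decay. To produce the fluctuations, \cite{D25} multiplies one column of an off-diagonal block, in a suitable basis, by $1\pm W^{-1/2}$. This changes every entry of the block. It is therefore unavailable when some entries are forced to vanish.

\subsubsection{Our approach}

We keep all the $T_i$ fixed. Let $a=-T_{j-1}^*u_{j-1}/\|u_{j-1}\|$ and $b=X_ja$, so that $r_j=\log\|b\|$. For a vector $w$ with $w^*a=1$, consider
\begin{equation}\label{eq_stretch}
X_j\mapsto X_j+(e^h-1)\big(bw^*+wb^*-(a^*b)\,ww^*\big),
\end{equation}
with all the other $X_i$ held fixed. This multiplies $u_j,\dots,u_n$ by $e^h$. Among the blocks of $H$ it changes only $V_{j-1}$ and $V_j$, each by a matrix of rank at most two. If these changes have norm $O(h)$, the log-density has second derivative $O(W)$ in $h$. That is what fluctuations of size $W^{-1/2}$ require.

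The change in $V_j$ involves $\Gamma_jw$, and $\|\Gamma_j\|$ is typically of order $W$. So $w$ must avoid the large eigenvectors of $\Gamma_j$. On the other hand, $w$ must stay constant along \eqref{eq_stretch}, so it cannot be read off from $\Gamma_j$. We use the fact that $\Gamma_j$ differs from $-\Sigma_j$ by a bounded matrix, while \eqref{eq_stretch} does not move $\Sigma_j$. We obtain $w$ by projecting $a$ off the large eigenvectors of $\Sigma_j$.

For a general profile, the change in $V_j$ must also be small where the noise is weak. We split off a multiple of $(\Lambda^-)^{-1}Y(\Lambda^-)^{-1}$ from the noise, with $Y$ a GOE matrix, and condition on the remainder. The requirement then becomes at most $W/100$ further linear constraints on $w$.

\subsection{Controlling the self-energies}

We must show that $a$ keeps a fixed fraction of its length under these projections. The gap comparison shows that each self-energy has few large eigenvalues, however singular the next one is (Lemma \ref{lemma_small}). So we discard only a subspace of small dimension. This subspace does not depend on $G_{j-1}$. Lemma \ref{lemma_spread}, applied with the noise $G_{j-1}$, then shows that $a$ does not lie close to it.

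\section{Localization of band matrices: Proof of Theorems \ref{thm_band} and \ref{thm_block}}\label{sec_band}

\subsection{Band matrices are regular chains}

Fix $|E|\le K$. In the setting of Theorem \ref{thm_block}, any set of consecutive blocks of $H-E$ is a $2K$-regular chain with $\Lambda^\pm=I$. The next proposition gives the analogue for Theorem \ref{thm_band}.

\begin{proposition}\label{prop_regular}
In the interval case of Theorem \ref{thm_band}, the restriction of $H-E$ to any $nW$ consecutive indices is a $K'$-regular chain, where $K'=K'(K,f)$.
\end{proposition}

\begin{proof}
Let $G_i$ and $A_i$ be the diagonal blocks of $G$ and $M-E$. Set
\[
\Lambda^+_x:=f\big((W-x)/W\big)^{-1/2},\qquad \Lambda^-_x:=f\big((x-1)/W\big)^{-1/2}.
\]
At most $W/100$ of the $\Lambda_x^-$ exceed $f(0.99)^{-1/2}$, which gives (i). Within a block, $|x-y|\le W-\min(x,y)$ and $|x-y|\le\max(x,y)-1$. Within a half, $|x-y|\le W/2$. Since $f$ is non-increasing, (ii) follows.

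The entry $(x,y)$ of $T_i$ lies at distance $W+y-x\ge\max(W-x,\,y-1)$ from the diagonal of $H$. Thus the Gaussian parts of $\Lambda^+T_i$ and $\Lambda^-T_i^*$ have variances at most $K/W$. The weights are at most $\sqrt K$ on every row and column where the deterministic part is nonzero. Lemma \ref{lemma_standard} now gives the norm bounds in (iii).

It remains to count small singular values. Let $q=400$, $m=\lfloor W/q\rfloor$ and $J_k=\{(k-1)m+1,\dots,km\}$. Let $Z$ be the square submatrix of $T_i$ with rows $J_3\cup\dots\cup J_q$ and columns $J_1\cup\dots\cup J_{q-2}$. Its entries in $J_{k+2}\times J_k$ have variance at least $f(1-1/q)/(KW)$. For $0<\tau\le1$,
\[
\det(Z^*Z+\tau^2)^{-\beta/2}=\int e^{-\pi\|Zv\|^2-\pi\tau^2\|v\|^2}\,\mathrm dv .
\]
The coordinates of $Zv$ are independent Gaussians. Those indexed by $J_{k+2}$ have variance at least $c\|v_{J_k}\|^2/W$. Taking expectations and then using polar coordinates,
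\[
\E\det(Z^*Z+\tau^2)^{-\beta/2}\le\left(\int_{\F^m}\big(1+c\|v\|^2/W\big)^{-\beta m/2}e^{-\pi\tau^2\|v\|^2}\mathrm dv\right)^{q-2}\le C^W\tau^{-q}.
\]
If $\|Z\|\le C$ and $Z$ has at least $W/q$ singular values below $\tau$, then $\det(Z^*Z+\tau^2)^{-\beta/2}\ge C^{-W}\tau^{-W/q}$. By Markov's inequality, this event has probability at most $e^{-W}$ when $\tau$ is a small enough constant. Outside it and $\{\|Z\|>C\}$, interlacing shows that $T_i$ has at most $3W/q+q\le W/100$ singular values below $\tau$.
\end{proof}

\subsection{Decay of the resolvent}

Write $R:=(H-E)^{-1}$, and let $R_\Omega$ be the resolvent of the restriction of $H$ to an index set $\Omega$. We claim that, with $s=1/60$,
\begin{equation}\label{eq_entry}
\E|R(y,x)|^s\le W^Ce^{-c\,d(x,y)/W^2}.
\end{equation}
By Lemma \ref{lemma_apriori} we may assume $d(x,y)\ge10W$.

Consider the interval first, with $x<y$. Choose $n\ge(y-x)/W-3$ consecutive blocks strictly between $x$ and $y$, and let $\mathcal I$ be their union. Let $\mathcal L$ and $\mathcal R$ be the indices to the left and right of $\mathcal I$. Two applications of the resolvent identity give
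\[
R(y,x)=R(y,\mathcal R)\,H_{\mathcal R,n}\,R_{\mathcal I}(n,1)\,H_{1,\mathcal L}\,R_{\mathcal L\cup\mathcal I}(\mathcal L,x),
\]
where $1$ and $n$ denote the end blocks of $\mathcal I$. Only the indices of $\mathcal L$ and $\mathcal R$ within distance $W$ of $\mathcal I$ contribute. Apply H\"older's inequality to the five factors. Bound the middle one by Theorem \ref{thm_chain} and the others by Lemmas \ref{lemma_standard} and \ref{lemma_apriori}. This proves \eqref{eq_entry} with exponent $1/20$, and hence with exponent $1/60$.

On the cycle, let $\Omega$ be the arc of radius $d(x,y)/2$ around $x$. The restriction of $H$ to $\Omega$ is an instance of the interval case, and
\[
R(y,x)=-\sum_{z\in\Omega,\;z'\notin\Omega}R(y,z')H_{z'z}R_\Omega(z,x).
\]
There are at most $2W^2$ nonzero terms, and each has $d(z,x)\ge d(x,y)/2-W-1$. H\"older's inequality with three factors gives \eqref{eq_entry}.

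\subsection{From the resolvent to the eigenvectors}

This step is standard \cite[Chapter 7]{AW}; we include it to track the dependence on $W$. Let $x\ne y$ and condition on all entries except $v=H_{xx}$. The variable $v$ has a Gaussian density $\rho$ with standard deviation $\sigma_x\ge(KW)^{-1/2}$. By the Schur complement formula,
\[
R(x,x)=\frac{1}{v-g(E)},\qquad R(y,x)=\frac{\kappa(E)}{v-g(E)},
\]
where $g$ and $\kappa$ are rational functions that do not depend on $v$, and $g'>0$.

For all but finitely many $v$, the eigenvalues with $\psi(x)\ne0$ are the solutions of $g(\lambda)=v$. They satisfy $|\psi(x)|^2=1/g'(\lambda)$ and $\psi(y)=\kappa(\lambda)\psi(x)$. Changing variables from $v$ to $\lambda$,
\[
\E_v\sum_{|\lambda_k|\le K}|\psi_k(x)|^{2-s}|\psi_k(y)|^s=\int_{-K}^K\rho(g(E))|\kappa(E)|^s\,\mathrm dE .
\]
On the interval of length $\sigma_x$ that starts at $g(E)$ and points toward the mean of $v$, we have $\rho\ge e^{-1/2}\rho(g(E))$. Therefore
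\[
\E_v|R(y,x)|^s\ge e^{-1/2}\sigma_x^{1-s}\rho(g(E))|\kappa(E)|^s.
\]
H\"older's inequality, $\sum_k|\psi_k(y)|^2=1$ and Jensen's inequality now give
\[
\mathcal Q(x,y)\le\left(C\sqrt W\int_{-K}^K\E|R(y,x)|^s\,\mathrm dE\right)^{1/(2-s)}.
\]
Together with \eqref{eq_entry} and $\mathcal Q(x,x)\le1$, this proves Theorems \ref{thm_band} and \ref{thm_block}. \qed

\section{Decay along a chain: Proof of Theorem \ref{thm_chain}}\label{sec_chain}

Until Section \ref{sec_complete} we condition on the $A_i$ and $T_i$, and we assume that they all satisfy the bounds in Definition \ref{def_chain}(iii). In particular $\|T_i\|\le K$. We use the notation of Section \ref{sec_schur}, and $j$ always denotes an even index in $\{2,\dots,n\}$.

\subsection{Defining the independent increments}

Put $\sigma^2=1/(2K)$. Let $\Lambda_i=\Lambda^+$ for odd $i$ and $\Lambda_i=\Lambda^-$ for even $i$. By Definition \ref{def_chain}(ii), we can split
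\[
G_i=G_i^\flat+\sigma\Lambda_i^{-1}Y_i\Lambda_i^{-1},
\]
where $Y_i$ is a standard GOE or GUE matrix independent of the Gaussian matrix $G_i^\flat$. Set $A_i^\flat=A_i+G_i^\flat$. By \eqref{eq_right},
\begin{equation}\label{eq_Y}
\sigma Y_i=\Lambda_i\big(X_i^{-1}+T_iX_{i+1}T_i^*-A_i^\flat\big)\Lambda_i,
\end{equation}
with the middle term absent for $i=n$. The map $(V_i)\mapsto(\Gamma_i)$ is triangular with Jacobian $1$. Inversion on Hermitian matrices has Jacobian $|\det X|^{-\beta(W-1)-2}$. So, given the $G_i^\flat$, the density of $(X_1,\dots,X_n)$ is proportional to
\begin{equation}\label{eq_density}
\prod_{i=1}^n\exp\left(-\frac{\beta W}{4}\tr Y_i^2\right)|\det X_i|^{-\beta(W-1)-2}.
\end{equation}
Let $\mathcal G_0$ be generated by all the $G_i^\flat$ and by the $X_i$ with $i$ odd. Given $\mathcal G_0$, the even-indexed matrices $X_j$ are independent. Each $X_j$ enters the exponentials in \eqref{eq_density} only through $Y_{j-1}$ and $Y_j$.

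Define
\[
a_j:=-T_{j-1}^*u_{j-1}/\|u_{j-1}\|,\qquad X_ja_j=e^{r_j}\theta_j\quad\text{with }\|\theta_j\|=1,
\]
so that $e^{r_j}=\|u_j\|/\|u_{j-1}\|$. All the $u_i$ and $a_j$ are nonzero almost surely, because the $X_i$ have a joint density and $T_i\ne0$.

Let $L:=K^2/\eps$, with $\eps$ from Lemma \ref{lemma_small}. Call an eigenvector of a self-energy {\em large} if its eigenvalue exceeds $L$ in modulus. Let $P_j$ be the orthogonal projection onto the space of vectors $w$ such that
\begin{equation}\label{eq_constraints}
w\perp\text{all large eigenvectors of }\Sigma_j,\qquad \big((A_j^\flat-\Sigma_j)w\big)_x=0\ \text{ whenever }\Lambda^-_x>K .
\end{equation}
Set $w_j:=P_ja_j/\|P_ja_j\|^2$, or $w_j:=a_j/\|a_j\|^2$ if $P_ja_j=0$. In both cases $w_j^*a_j=1$.

Since $\F^W=\mathrm{span}(a_j)\oplus w_j^\perp$, a Hermitian matrix $X$ is determined by two independent pieces of data. One is the vector $Xa_j$, which ranges over the real-linear space $\{b:a_j^*b\in\mathbb R\}$ of dimension $\beta(W-1)+1$. The other is the compression of $X$ to $w_j^\perp$. Let $\zeta_j$ consist of $\theta_j$ and the compression of $X_j$. Then $(\zeta_j,r_j)$ are coordinates for $X_j$, in which Lebesgue measure has the factor $e^{(\beta(W-1)+1)r_j}\mathrm dr_j$. Let $\mathcal G$ be generated by $\mathcal G_0$ and all the $\zeta_j$.

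\begin{lemma}\label{lemma_independent}
Given $\mathcal G$, the $r_j$ are independent, with densities $p_j$ satisfying
\begin{equation}\label{eq_logp}
\log p_j(r)=-\frac{\beta W}{4}\big(\tr Y_{j-1}^2+\tr Y_j^2\big)-\big(\beta(W-1)+2\big)\log|\det X_j|+\big(\beta(W-1)+1\big)r+\mathrm{const}.
\end{equation}
Here $X_j,Y_{j-1},Y_j$ are viewed as functions of $r=r_j$. Moreover, $\|u_n\|=Z_0\exp(\sum_jr_j)$ for a $\mathcal G$-measurable $Z_0>0$.
\end{lemma}

\begin{proof}
The projections $P_j$ and the vector $u_1$ are $\mathcal G_0$-measurable. For $j<n$ we have $u_{j+1}=-\|u_j\|X_{j+1}T_j^*\theta_j$. So the direction of $u_{j+1}$ and the ratio $\|u_{j+1}\|/\|u_j\|$ are functions of $\mathcal G_0$ and $\theta_j$. This gives the formula for $\|u_n\|$. It also shows that $a_j$ and $w_j$ are determined by $\mathcal G_0$ and $\zeta_{j-2}$, and do not involve any earlier $r_{j'}$.

Now pass to the coordinates $(\zeta_j,r_j)$ for $j=2,4,\dots$ in turn. The conditional law given $\mathcal G_0$ becomes
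\[
\prod_j\mu_j(\mathrm d\zeta_j\mid\zeta_2,\dots,\zeta_{j-2})\;p_j(r_j\mid\zeta_2,\dots,\zeta_j)\,\mathrm dr_j
\]
for some probability kernels $\mu_j$. By \eqref{eq_density}, $p_j$ is given by \eqref{eq_logp}.
\end{proof}

\subsection{Showing that the stretch is cheap with high probability}

For a constant $C_1$, let $\mathcal A_j$ be the event that
\begin{equation}\label{eq_good}
\|Y_{j-1}\|,\quad\|Y_j\|,\quad\|w_j\|,\quad\|\Lambda^-(A_j^\flat-\Sigma_j)w_j\|,\quad e^{r_j}\qquad\text{are all at most }C_1 .
\end{equation}
This event is determined by $\mathcal G$ and $r_j$.

\begin{lemma}\label{lemma_good}
If $C_1=C_1(K)$ is large enough, then $\P(\mathcal A_j)\ge1-e^{-cW}$.
\end{lemma}

\begin{proof}
Each exceptional event below has probability at most $e^{-cW}$. By Lemma \ref{lemma_standard}, we may assume that $Y_i$, $G_i^\flat$ and $V_i$ have norm at most $C$ for $i\in\{j-1,j\}$.

\medskip\noindent{\em Step 1: the self-energies have few large eigenvectors.}
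For $i<n$, condition on the blocks to the right of $i+1$ and apply Lemma \ref{lemma_small} to $\Gamma_{i+1}=(A_{i+1}-\Sigma_{i+1})+G_{i+1}$. It shows that $X_{i+1}$ is the sum of a matrix of norm at most $1/\eps$ and a matrix of rank at most $W/100$. The same is then true of $\Sigma_i=T_iX_{i+1}T_i^*$, with $L$ in place of $1/\eps$. So $\Sigma_i$ has at most $W/100$ large eigenvectors. The argument for $\Sigma_i'$ is symmetric. We assume these bounds for $i\in\{j-1,j\}$.

Condition on the noise outside block $i$. By \eqref{eq_left}, $(D_i+G_i)u_i=\phi_i$, where $D_i=A_i-\Sigma_i-\Sigma_i'$ and $\phi_i$ are now fixed. The matrix $D_i$ is bounded by $K+2L$ on a subspace of codimension at most $W/50$. Hence Lemma \ref{lemma_spread} applies to $u_i$, with any suitable $Q$ that does not depend on the noise in block $i$.

\medskip\noindent{\em Step 2: bounding $w_j$.}
Take $i=j-1$ and $Q=P_jT_{j-1}^*$. By \eqref{eq_constraints} and Definition \ref{def_chain}(i), $I-P_j$ has rank at most $2W/100$. So $Q$ has at most $3W/100$ singular values below $1/K$. It depends only on the noise in blocks $j,\dots,n$. Lemma \ref{lemma_spread} gives $\|P_ja_j\|\ge c$, and hence $\|w_j\|\le C$. By \eqref{eq_constraints},
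\[
\|\Lambda^-(A_j^\flat-\Sigma_j)w_j\|\le K(\|A_j^\flat\|+L)\|w_j\|\le C.
\]

\medskip\noindent{\em Step 3: bounding $r_j$.}
Let $P'$ project onto the orthogonal complement of $\phi_{j-1}$ and the large eigenvectors of $\Sigma'_{j-1}$. The first equation in \eqref{eq_left} gives
\[
\|P'T_{j-1}u_j\|\le(\|V_{j-1}\|+L)\|u_{j-1}\|.
\]
The matrix $Q=P'T_{j-1}$ has at most $2W/100+1$ singular values below $1/K$, and it does not depend on the noise in block $j$. Lemma \ref{lemma_spread} with $i=j$ gives $\|u_j\|\le C\|Qu_j\|\le C\|u_{j-1}\|$.
\end{proof}

\subsection{Bounding the density ratio}

\begin{lemma}\label{lemma_ratio}
There is $h_0=h_0(K)\in(0,1)$ with the following property. If \eqref{eq_good} holds at $r_j=r$, then
\[
p_j(r+h)\,p_j(r-h)\ge e^{-CWh^2}p_j(r)^2\qquad\text{for all }|h|\le h_0.
\]
\end{lemma}

\begin{proof}
Drop the index $j$ from $X,\Gamma,a,w$, and evaluate everything at $r_j=r$. Put $b=Xa$ and $t=a^*b\in\mathbb R$. Define
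\[
U:=[\,b,\ w\,]\in\F^{W\times2},\qquad J:=\begin{pmatrix}0&1\\1&-t\end{pmatrix},\qquad\Theta:=U^*\Gamma UJ .
\]
The matrix $UJU^*=bw^*+wb^*-tww^*$ sends $a$ to $b$, and its compression to $w^\perp$ is zero. So replacing $r$ by $r+h$, with $\zeta_j$ fixed, replaces $X$ by $X(h)=X+\tau UJU^*$, where $\tau=e^h-1$. This is the map \eqref{eq_stretch}. By the Woodbury identity,
\[
X(h)^{-1}=\Gamma-\tau\,(\Gamma U)J(I+\tau\Theta)^{-1}(\Gamma U)^*,\qquad\det X(h)=\det X\cdot\det(I+\tau\Theta).
\]
Substituting into \eqref{eq_Y},
\begin{align*}
\sigma Y_{j-1}(h)&=\sigma Y_{j-1}+\tau\,(\Lambda^+T_{j-1}U)\,J\,(\Lambda^+T_{j-1}U)^*,\\
\sigma Y_{j}(h)&=\sigma Y_{j}-\tau\,(\Lambda^-\Gamma U)\,J(I+\tau\Theta)^{-1}(\Lambda^-\Gamma U)^*.
\end{align*}

We check that each factor is bounded. Since $\|a\|\le K$, \eqref{eq_good} bounds $U$ and $J$. Definition \ref{def_chain}(iii) then bounds $\Lambda^+T_{j-1}U$. Next, $\Gamma U=[\,a,\ \Gamma w\,]$. We have $\|\Lambda^-a\|\le\|\Lambda^-T_{j-1}^*\|\le K$, and
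\[
\Lambda^-\Gamma w=\Lambda^-(A_j^\flat-\Sigma_j)w+\sigma Y_j(\Lambda^-)^{-1}w
\]
is bounded by \eqref{eq_good}. Hence $\Lambda^-\Gamma U$, $\Gamma U$ and $\Theta$ are bounded. Choose $h_0$ so that $\|\tau\Theta\|\le1/2$ for $|h|\le h_0$.

Both $Y_{j-1}(h)$ and $Y_j(h)$ now have the form $Y+Z\Xi(h)Z^*$. Here $Y$ and $Z\in\F^{W\times2}$ have bounded norm, and $\Xi(h)$ is a $2\times2$ matrix that is bounded together with its first two derivatives. In the expansion
\[
\tr(Y+Z\Xi Z^*)^2=\tr Y^2+2\tr(Z^*YZ\,\Xi)+\tr(Z^*Z\,\Xi)^2,
\]
the terms that depend on $h$ involve only bounded $2\times2$ matrices. Their second derivatives are therefore $O(1)$, as is that of $\log|\det(I+\tau\Theta)|$. By \eqref{eq_logp}, $|(\log p_j)''|\le CW$ on $[r-h_0,r+h_0]$, and the lemma follows.
\end{proof}

The next lemma follows the Mermin--Wagner argument of \cite{CPSS,D25}. Write $\pi_j:=\P(\mathcal A_j\mid\mathcal G)$ and $m_j(s):=\E[e^{sr_j}\mid\mathcal G]$. These moments are almost surely finite for $0\le s\le1/2$, by Lemmas \ref{lemma_apriori} and \ref{lemma_independent}.

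\begin{lemma}\label{lemma_gain}
Almost surely, $m_j(1/4)^2\le e^{-c\pi_j/W}\,m_j(1/2)$.
\end{lemma}

\begin{proof}
All probabilities in this proof are conditional on $\mathcal G$. Let $h=h_0/\sqrt W$. By Lemma \ref{lemma_ratio} and the AM--GM inequality, $p_j(r+h)+p_j(r-h)\ge c\,p_j(r)$ whenever \eqref{eq_good} holds at $r$.

Let $I$ be an interval of length less than $h$. The intervals $I-h$, $I$ and $I+h$ are disjoint. Integrating over the points of $I$ at which \eqref{eq_good} holds gives
\[
\P(r_j\notin I)\ge c\,\P(\{r_j\in I\}\cap\mathcal A_j)\ge c\,\big(\pi_j-\P(r_j\notin I)\big).
\]
Thus $\P(r_j\notin I)\ge c\pi_j$, with a smaller $c$.

The variable $\xi=e^{r_j/4}/m_j(1/4)$ has mean $1$. The condition $|\xi-1|\le h/20$ confines $r_j$ to an interval of length less than $h$. Hence
\[
\frac{m_j(1/2)}{m_j(1/4)^2}=1+\E(\xi-1)^2\ge1+\frac{h^2}{400}\,c\pi_j\ge e^{c'\pi_j/W}. \qedhere
\]
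\end{proof}

\subsection{Completing the proof}\label{sec_complete}

\paragraph{Chains with $n\le2W^2$.}
By Lemmas \ref{lemma_independent} and \ref{lemma_gain} and the Cauchy--Schwarz inequality,
\[
\E\|u_n\|^{1/4}=\E\Big[Z_0^{1/4}\prod_jm_j(1/4)\Big]\le\big(\E\|u_n\|^{1/2}\big)^{1/2}\Big(\E\,e^{-\frac cW\sum_j\pi_j}\Big)^{1/2}.
\]
The first factor is at most $W^C$, by Lemma \ref{lemma_apriori}. For the second, conditional Jensen's inequality and Lemma \ref{lemma_good} give
\[
\E\,e^{-\frac cW\sum_j\pi_j}\le\E\,e^{-\frac cW\sum_j\mathbf 1_{\mathcal A_j}}\le e^{-c\lfloor n/2\rfloor/W}+ne^{-cW}.
\]

Now remove the conditioning on the $A_i$ and $T_i$. The bounds in Definition \ref{def_chain}(iii) fail for some $i$ with probability at most $ne^{-W/K}$. By Cauchy--Schwarz and Lemma \ref{lemma_apriori}, this event contributes at most $W^C(ne^{-W/K})^{1/2}$. Since $n/W\le2W$, every term is at most $W^Ce^{-cn/W}$. Summing over the $W$ basis vectors $e$ proves the theorem for $n\le2W^2$.

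\paragraph{Longer chains.}
Let $F(n)$ be the supremum of $\E\|H^{-1}(n,1)\|^{1/4}$ over $K$-regular chains of length $n$. For $1<k<n$, the Schur complement formula gives
\[
H^{-1}(n,1)=H_{[k+1,n]}^{-1}(n,k+1)\;T_k^*\;H^{-1}(k,k)\;T_{k-1}^*\;H_{[1,k-1]}^{-1}(k-1,1),
\]
where $H_{[i,i']}$ is the restriction of $H$ to blocks $i,\dots,i'$. Only the middle factor depends on $G_k$. Average over $G_k$ first, using Lemma \ref{lemma_apriori}. The other four factors are independent, so
\[
F(n)\le W^CF(k-1)F(n-k).
\]
Take $k=W^2+1$. For $W\ge W_0$, the first case gives $W^CF(W^2)\le e^{-c'k/W}$. Thus $F(n)\le e^{-c'k/W}F(n-k)$ for $n>2W^2$, and induction on $n$ completes the proof. \qed

\section{Few small eigenvalues: Proof of Lemma \ref{lemma_small}}\label{sec_small}

\paragraph{Step 1: a single GOE or GUE block.}
Let $m$ be the size of one of the halves. Let $Y$ be an $m\times m$ GOE or GUE matrix, scaled to have off-diagonal variance $1/(2KW)$. This scaling differs from the standard one by a factor of order one. The semicircle density is bounded, so Lemma \ref{lemma_standard}(b) gives an $\eps=\eps(K)$ with the following property. With probability at least $1-e^{-cW}$, no interval of length $2\eps$ contains more than $W/200$ eigenvalues of $Y$.

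Let $D'$ be any Hermitian matrix, and use the coupling of Lemma \ref{lemma_comparison}. If $k$ consecutive eigenvalues of $D'+Y$ lie in an interval of length $2\eps$, then so do the $k$ eigenvalues of $Y$ with the same indices. Hence, with probability at least $1-e^{-cW}$, the matrix $D'+Y$ has at most $W/200$ eigenvalues in $[-\eps,\eps)$.

\paragraph{Step 2: combining the halves.}
Let $Z=D+G$. Let $\Pi_1,\Pi_2$ project onto the two halves, and let $\nu(\cdot)$ count negative eigenvalues. The number of eigenvalues of $Z$ in $[-\eps,\eps)$ is
\[
\big[\nu(Z-\eps\Pi_1-\eps\Pi_2)-\nu(Z+\eps\Pi_1-\eps\Pi_2)\big]+\big[\nu(Z+\eps\Pi_1-\eps\Pi_2)-\nu(Z+\eps\Pi_1+\eps\Pi_2)\big].
\]
The two matrices in the first bracket share the block $Z_{22}-\eps$, which is almost surely invertible. Inertia is additive under Schur complements. So this bracket equals the number of eigenvalues in $[-\eps,\eps)$ of
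\[
Z_{11}-Z_{12}(Z_{22}-\eps)^{-1}Z_{21}.
\]
Since $G$ is admissible, splitting writes this matrix as $D'+Y$, with $Y$ as in Step 1 and independent of $D'$. The bracket is therefore at most $W/200$ with probability at least $1-e^{-cW}$. The second bracket is bounded in the same way, with the halves exchanged. \qed

\section{Spreading of solutions: Proof of Lemma \ref{lemma_spread}}\label{sec_spread}

Let $\mathcal B$ be the span of the right singular vectors of $Q$ with singular value below $1/K$. Then $\dim\mathcal B\le W/16$ and $\|Qv\|\ge\mathrm{dist}(v,\mathcal B)/K$ for all $v$. Let $\mathcal D$ be the subspace on which $D$ is bounded by $L'$. Set
\[
\mathcal S:=\mathcal D\cap(D\mathcal B)^\perp\cap\phi^\perp,
\]
and let $P$ project onto $\mathcal S$. The codimension of $\mathcal S$ is at most $W/50+W/16+1\le W/8$. Moreover $\|PD\|=\|DP\|\le L'$.

\paragraph{Step 1: $PG$ is bounded below on $\mathcal B$.}
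Fix a unit vector $b\in\mathcal B$, and choose a half $I$ with $\|b_I\|^2\ge1/2$. Split off from $G$ a GOE or GUE matrix $Y$ on $I\times I$ with off-diagonal variance $1/(2KW)$. By invariance, the component of $Yb$ in $\F^I\cap b^\perp$ is an isotropic Gaussian vector with variance at least $1/(4KW)$ per coordinate. The space $\mathcal S\cap\F^I\cap b^\perp$ has dimension at least $W/4$. Projecting onto it and conditioning on $G-Y$, we get, for small $\delta$,
\[
\P(\|PGb\|\le2\delta)\le(C\delta)^{\beta W/4}.
\]

By Lemma \ref{lemma_standard}, $\|G\|\le C_0$ with probability at least $1-e^{-W}$. The unit sphere of $\mathcal B$ has a $(\delta/C_0)$-net with at most $(3C_0/\delta)^{\beta W/16}$ points. For a small enough $\delta=\delta(K)$, a union bound shows that with probability at least $1-2e^{-W}$,
\begin{equation}\label{eq_tall}
\|G\|\le C_0\qquad\text{and}\qquad\|PGb\|\ge\delta\|b\|\quad\text{for all }b\in\mathcal B .
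\end{equation}

\paragraph{Step 2: using the equation.}
Assume \eqref{eq_tall} and let $(D+G)v=\phi$. Write $v=b+z$ with $b\in\mathcal B$ and $z\perp\mathcal B$. Since $P\phi=0$ and $PDb=0$, we have $PGb=-P(D+G)z$. Hence $\delta\|b\|\le(L'+C_0)\|z\|$, and
\[
\|v\|\le\Big(1+\frac{L'+C_0}{\delta}\Big)\|z\|\le K\Big(1+\frac{L'+C_0}{\delta}\Big)\|Qv\|. \qed
\]

\section{Conclusion and future work}

We have shown that Gaussian band matrices localize on the scale $W^2$ for every compactly supported profile comparable to a monotone one. For Gaussian entries, this answers the question of \cite{D25} about the proper band matrix. The proof treats the rest of the system as an arbitrary Hermitian perturbation of a single block, which is the situation that the gap comparison of \cite{MV} is built for.

Three restrictions remain. First, the diagonal blocks must have a Gaussian component. Second, the profile must be positive throughout the open band and zero outside it. Profiles with gaps in their support, or with infinite tails, seem to need a map that acts on more than two blocks. Third, Theorem \ref{thm_block} assumes that the off-diagonal blocks have nearly full rank. We expect that this last assumption can be removed.

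\end{document}
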